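# Beating the classification lower bound for online bin packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that online bin packing has a randomized algorithm with asymptotic competitive ratio below 1.5469. The best previous upper bound was 1.57822 and the lower bound for randomized algorithms is 1.54037, so this removes more than 80% of the gap. We also show that no algorithm, deterministic or randomized, has ratio below $280/181>1.5469$ if it sees small items only through finitely many size classes. This covers all algorithms of the Harmonic family. Hence the exact sizes of small items provably help.

The proof has two ingredients. First, we pair up a random sample of the items of size slightly above $1/7$, and use the exact room left by each pair. Second, we do not fix packing rules in advance. Linear programming duality turns the existence of an algorithm into a statement about supermartingales of superadditive functions, which we prove by induction.

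## 1 Introduction

An instance of online bin packing is a list of items with sizes in $(0,1]$. The items are revealed one at a time, and each must be put into a bin of capacity 1 at once and for good. We want to use few bins. An algorithm $\mathcal A$ may use random bits, and the list does not depend on them. Its *asymptotic competitive ratio* is
$$\limsup_{n\to\infty}\ \sup\{\mathbb E[\mathcal A(\sigma)]/n : \mathrm{OPT}(\sigma)=n\}.$$

**Definition 1.** A size is *large* if it lies in $(1/2,1]$, *medium* in $(1/3,1/2]$, a *quarter* in $(1/4,1/3]$, and *small* in $(0,1/4]$. Small sizes in $(1/7,0.154]$ are called *critical*.

**Classification algorithms.** The Harmonic algorithm of Lee and Lee [11] divides the sizes into intervals and packs each item according to its interval. Refinements of this idea led to Seiden's ratio of 1.58889 [14], but his framework cannot go below $19/12$ [13]. Heydrich and van Stee [9] passed this barrier, reaching 1.5813, by using the exact sizes of medium and large items. They showed that their own framework stops at 1.5762, and expected the true ratio to be nearer to 1.54. Balogh, Békési, Dósa, Epstein and Levin [3] then obtained 1.57829, which Martin [12] tuned to 1.57822.

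For each of these algorithms there is an $\eta>0$ such that its decisions do not depend on the exact sizes of items in $(1/7,1/7+\eta]$. We call any algorithm with this property a *classification algorithm*, whatever it does with other sizes.

**Our contribution.** We prove that randomized algorithms can come arbitrarily close to the ratio $99/64=1.546875$ (Theorem 2), whereas every classification algorithm has ratio at least $280/181=1.54696\ldots$ (Theorem 3).

The obstacle for classification is a bin holding three items of sizes close to $1/7$, $5/14$ and $1/2$. An algorithm should put two items of each of the first two kinds into one bin, but rounded sizes cannot show that they fit. We therefore set aside a random 5.7% of the critical items and pack them in pairs. Since the input cannot depend on the sample, these pairs are representative of all critical items.

Everything else is decided by a fractional strategy. We define a family of weighting functions, each giving weight at most $99/64$ to every feasible bin. We then show that some strategy never pays more than the largest of the total weights. By duality, it suffices to assign weighting functions to the outcomes of a random input so that every item is paid for in conditional expectation. All numerical inequalities in the proof involve a single variable and can be checked with a calculator.

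We do not determine the optimal ratio. Our bound is above the deterministic lower bound, so it does not show that randomization helps. The strategy is obtained by compactness, and we make no claim about running time.

**Related results.** Yao [16] gave a lower bound of $3/2$. It was raised to 1.54014 by van Vliet [15] and to $248/161\approx1.54037$ by Balogh, Békési and Galambos [5]. These constructions use fixed lists and apply to randomized algorithms as well (see also Chandra [6]). For deterministic algorithms, Balogh et al. [4] proved 1.54278 with adaptively chosen sizes. Theorem 3 uses their input and weights, with the adaptive part removed.

Duality over trees of inputs is a known source of lower bounds [1, 15]. Kesselheim et al. [10] use the minimax principle to get upper bounds for other fractional online problems. We also rely on superadditive dual feasible functions [7], linear grouping [8], and the partly filled bins of the Harmonic family. The use of exact sizes in [9] goes back to Babel et al. [2].

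## 2 The framework

Throughout, $R=99/64$ and $q=0.0285$. Let $\varepsilon>0$ be such that all interval endpoints in Section 3 are multiples of $\varepsilon$. We write $\bar x$ for $x$ rounded up to a multiple of $\varepsilon$.

We first study a fractional game with three kinds of resources:

- a *space* $s$, where $s$ is a multiple of $\varepsilon$;
- a *pair* $z$, for critical $z$, which stands for a bin with two items of size at most $z$;
- a *slot* $z$, for critical $z$, which stands for room of size $1/2-z$.

The player may perform the following operations in nonnegative real amounts.

- Pay 1 and obtain a space 1.
- Replace a space $s$ by spaces $s',s''<s$ with $s'+s''\le s$. A space 0 is discarded.
- Replace a pair $z$ by a space $1-2\bar z$, or by two slots $z$.

Requests arrive online. After each request the player performs operations and serves it, keeping all stocks nonnegative.

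- An *ordinary request* is a multiple $x$ of $\varepsilon$ that is neither medium nor critical. It consumes one space $x$.
- A *medium request* $m$ consumes one unit in total, made up of spaces $\bar m$ and slots $z\le1/2-m$.
- A *critical request* $z$ consumes $1-2q$ spaces $\bar z$. In addition, the player pays $q$ and obtains $q$ pairs $z$.

The *size* of a request is $x$, $\bar m$ or $\bar z$, respectively.

## 3 Weights

We use weighting functions $U$, called *modes* and named $\mathsf N,\mathsf K,\mathsf L,\mathsf Q$ and $\mathsf M_\theta$, where $\theta\in\{0\}\cup[1/7,0.154]$. In mode $\mathsf N$ an item of size $x$ has weight $Rx$. The other modes move weight from smaller items to large ones. Modes $\mathsf Q$ and $\mathsf M_\theta$ then move further weight to quarters and medium items. Put
$$a=0.876875,\qquad a_K=1.196875,\qquad y_1=0.55,\qquad y_2=1/R.$$

**Small items.** In mode $\mathsf K$ the weight is $a_Kx$. In modes $\mathsf L$ and $\mathsf Q$ it is $ax$ plus an *offset* from Table 1, and we denote it by $U_L(x)$ and $U_Q(x)$. In mode $\mathsf M_\theta$ it is $h(x)$, except that items above $1/6$ and critical items above $\theta$ have weight $U_L(x)$.

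*Table 1: small items.*

| size $x$ | offset in $\mathsf L$ | offset in $\mathsf Q$ | $h(x)$ |
|---|---|---|---|
| $(0,1/42]$ | 0 | 0 | $0.1875x$ |
| $(1/42,1/18]$ | 0 | 0 | $0.2x$ |
| $(1/18,1/12]$ | $0.063x$ | $0.063x$ | $0.29x$ |
| $(1/12,1/9]$ | $0.063x$ | $0.063x$ | $1/16-0.29(1/6-x)$ |
| $(1/9,1/8]$ | 0.0085 | 0.0085 | $1/16-0.2(1/6-x)$ |
| $(1/8,1/7]$ | 0.0125 | 0.0125 | $1/16-0.2(1/6-x)$ |
| $(1/7,0.154]$ | 0.0309 | 0.01425 | $1/16-0.1875(1/6-x)$ |
| $(0.154,1/6]$ | 0.01425 | 0.01425 | $1/16-0.1875(1/6-x)$ |
| $(1/6,1/5]$ | 0.0155 | 0.0155 | |
| $(1/5,0.211]$ | 0.04 | 0.021 | |
| $(0.211,1/4]$ | 0.021 | 0.021 | |

**Quarters.** In mode $\mathsf L$ the weight is $U_L(x)=R-1-a(1/2-x)-0.04$. In modes $\mathsf K,\mathsf Q,\mathsf M_\theta$ it is $\max\{U_L(x),(1-Rx)/2\}$. The two terms are equal at $z_0=0.2615\ldots$

**Medium items.** A medium item $m>0.45$ has weight $1/2$ in all modes except $\mathsf N$. For $m\le0.45$, put $\delta=m-1/3$ and $t=1/2-m$. Let $w_L=R-1-at-\text{offset}$, with the offset and $w_M$ given by Table 2. Let $w_K=w_L$ if $\delta\le1/42$, and $w_K=\min\{a_Km+0.0075,\,0.52\}$ otherwise. Then $w_L\le w_K\le w_M$.

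The weight is $w_K$ in mode $\mathsf K$, and $w_L$ in modes $\mathsf L$ and $\mathsf Q$. Let $\theta(m)=0$ if $m>5/14$, and $\theta(m)=\min\{1/2-m,0.154\}$ otherwise. Mode $\mathsf M_\theta$ *relieves* $m$ if $\theta\ge\theta(m)$. In that case the weight is $w_M$, and otherwise it is $w_L$.

*Table 2: medium items. The constant terms in the last two columns are rounded.*

| $\delta$ | offset | $w_M$ | $d=1-Rm-w_L$ | $\rho=w_M-w_L$ |
|---|---|---|---|---|
| $(0,1/42]$ | 0.0309 | $31/64+0.1875\delta$ | $0.114546-2.42375\delta$ | $0.114546-0.689375\delta$ |
| $(1/42,1/24]$ | 0.0125 | $31/64+0.2\delta$ | $0.096146-2.42375\delta$ | $0.096146-0.676875\delta$ |
| $(1/24,1/18]$ | 0.0085 | $31/64+0.2\delta$ | $0.092146-2.42375\delta$ | $0.092146-0.676875\delta$ |
| $(1/18,1/12]$ | $0.063t$ | $31/64+0.29\delta$ | $0.094146-2.48675\delta$ | $0.094146-0.649875\delta$ |
| $(1/12,7/60]$ | $0.063t$ | 0.52 | $0.094146-2.48675\delta$ | |

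**Large items.** Let $g(y)=\min\{0.7(y-0.549),\,0.054\}$. In all modes except $\mathsf N$, the weight is $1+g(y)$ for $y\in(y_1,y_2]$ and 1 for other large $y$. The one exception is that in mode $\mathsf K$, an item $y\le y_1$ has weight $\min\{1,a_Ky+0.3425\}$.

**Lemma 1.** *In every mode, every feasible bin has weight at most $R$.*

**Proof.** Items that are not large have weight at most $Rx$. So we may assume that the mode is not $\mathsf N$ and that the bin has a large item $y$. It then has at most one medium item or quarter.

In mode $\mathsf K$, the weights are at most $a_Kx$, plus $0.3425$ for the large item and $0.0075$ for a medium item or quarter. The total is at most $a_K+0.35=R$.

For the other modes, replace $y$ by an item of size $1/2$ and weight 1, together with a filler of size $y-1/2$ that carries the excess weight. For $y\in(y_1,y_2]$ we have $g(y)\le h(y-1/2)\le a(y-1/2)$. We must show that the remaining half bin has weight at most $R-1$. If it has no medium item or quarter, this holds because small items weigh at most $2(R-1)x$.

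*Medium item $m$.* The other items have total size at most $t=1/2-m$. Distinguishing cases by the largest of them, Table 1 shows that their $\mathsf L$-offsets sum to at most the offset in Table 2. Weights of small items in $\mathsf Q$ and $\mathsf M_\theta$ are at most those in $\mathsf L$, so $w_L$ is admissible. For $m>0.45$, use $0.05a<R-3/2$.

If $m$ is relieved, all other items weigh at most $h$. An item above $1/7$, $1/9$ or $1/12$ leaves less than $1/42$, $1/18$ or $1/12$, respectively, where the slope of $h$ is at most its own. This gives the bound $R-1-w_M$.

*Quarter $x$.* The other items have total size below $1/4$. Their offsets sum to at most 0.04 in $\mathsf L$ and 0.021 in $\mathsf Q$. The extreme cases in $\mathsf Q$ are $0.01425+0.063\cdot3/28$, $0.0125+0.0085$ and $0.021$. This settles both modes, since $R-1-a(1/2-x)-0.021\ge(1-Rx)/2$.

In $\mathsf M_\theta$, only $x<z_0$ needs an argument, and only if the bin has a critical item or an item in $(1/5,0.211]$. The other items then weigh at most $0.166+0.47\cdot3/28$ or $U_L(0.211)+0.2\cdot0.039$. Both values are below $0.24<R-1-(1-Rx)/2$. ∎

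**Weights of requests.** For a critical multiple $x$ of $\varepsilon$, define
$$r_x=0.582+21(x-\tfrac17),\qquad \varphi_x=q/r_x,\qquad \psi_x=U_L(x)-h(x)-\varphi_x,$$
$$T_x=Rx-U_L(x),\qquad c_x=T_x-\varphi_x,\qquad b_x=3Rx-\tfrac12-2T_x .$$
Substitution gives
$$\begin{gathered}\varphi_x\le\psi_x\le c_x+b_x,\qquad r_x\psi_x\le b_x,\\ 0.049\le\psi_x\le0.071,\qquad 0.0158\le c_x\le0.038,\qquad 0.0333\le b_x\le0.0701.\end{gathered}\tag{1}$$

A request has the weight of an item of its size, with two adjustments. Whether a medium request is relieved is decided by its exact value $m$. A critical request $z$ of size $x$ has the following weight in $\mathsf M_\theta$:
$$U_L(x)-\psi_x\mathbf 1[\theta>x-\varepsilon]-\varphi_x\mathbf 1[\theta\ge z].$$
Let $F(\sigma)$ be the maximum over all modes of the total weight of a request sequence $\sigma$.

**Theorem 1.** *The fractional game has a deterministic strategy that pays at most $F(\sigma)$ on every sequence $\sigma$.*

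The next two sections prove this theorem.

## 4 The dual program

A *priced tree* is a finite rooted tree with a request at each node other than the root. It comes with a random downward path from the root, called the *run*, which may stop at any node. Each node has nonnegative values $V(s)$ and $Y(z)$ and a price $\pi$, with the following properties.

1. $V$ is nondecreasing and superadditive on $[0,1]$, with $V(1)\le1$. Also $Y(z)\ge V(1-2\bar z)$.
2. Along the run, each $V(s)$ and each $Y(z)$ is a supermartingale. They are taken to be 0 after the run stops.
3. An ordinary request $x$ has $\pi=V(x)$. A medium request $m$ has $\pi\le V(\bar m)$, and $2\pi\le Y(z)$ for all $z\le1/2-m$. A critical request $z$ has $\pi=(1-2q)V(\bar z)+q(1-Y(z))$.

A *marking* assigns a mode to each run, and may divide the runs that stop at a node among several modes. At a node, $\Pr$ and $\mathbb E$ are conditional on reaching that node. The *promise* of a node is the inequality $\mathbb E\,U\ge\pi$, where $U$ is the weight of its request in the mode of the run.

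**Lemma 2.** *If every priced tree has a marking that keeps all promises, then Theorem 1 holds.*

**Proof.** Take a finite, prefix-closed set of sequences, viewed as a tree. Strategies that pay at most $F$ on all of them are the solutions of a finite linear system. Suppose that there is no solution.

Farkas' lemma gives nonnegative multipliers for the cost constraints and the stock constraints. Let $\omega_v$ be the multiplier of the cost constraint at $v$. Summing over the subtree of $v$, let $\Omega_v$ be the total of these multipliers, and let $\Psi_v$ be the corresponding total for each resource.

If we value money at $\Omega_v$ and resources at $\Psi_v$, no operation at $v$ is profitable. Moreover, the cheapest ways of serving the requests have total value above $\sum_v\omega_vF(\sigma_v)$. Nodes with $\Omega_v=0$ contribute at most 0 to this total, and we delete them.

Let the run reach $v$ with probability proportional to $\Omega_v$. Obtain $V$, $Y$ and $\pi$ by dividing the values at $v$ by $\Omega_v$, and extend $V$ to all of $[0,1]$ by rounding down. This gives a priced tree with $\sum_v\Omega_v\pi_v>\sum_v\omega_vF(\sigma_v)$. Summing the promises of a marking gives the opposite inequality, a contradiction.

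On any fixed sequence, the amounts of all operations are bounded in terms of $F$, because splitting only creates smaller spaces. By Tychonoff's theorem, a single strategy works for all sequences. ∎

### 4.1 Medium items

For $y\in[y_1,y_2]$ let
$$\beta(y)=1-Ry,\qquad \ell(y)=\frac{\beta(y)}{\beta(y)+g(y)},$$
and let $\ell(y)=0$ for $y>y_2$. The function $\ell$ is nonincreasing. For $y_1<y<y_2$, it is the fraction of runs outside $\mathsf N$ that gives the item $y$ an expected weight of 1.

For a medium size $m\le0.45$, write $\ell=\ell(1-m)$ and $D_i=Rm-w_i$ for $i\in\{L,K,M\}$. Put
$$r=\frac d\rho,\qquad \mu_0=\frac{d+\ell D_K}{2\rho},\qquad \gamma=\frac{1-D_L}{\rho}.$$
We have $\ell=0$ for $\delta\le2/99$. For larger $\delta$, the function $\ell$ is linear fractional and concave on each side of the kink of $g$. Taking tangents gives
$$\ell\le28.7(\delta-\tfrac2{99}),\qquad \ell\le11\delta-0.053,\qquad \ell\le0.803+7.2(\delta-\tfrac1{12})\ \text{ if }\delta\ge\tfrac1{12}.\tag{2}$$

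**Lemma 3.** *The following hold.*

(a) $\ell D_L\le Rm-1/2$.

(b) *If $\delta>1/12$, then $d+\ell D_K\le0$.*

(c) *If $0.387\le m\le5/12$, then $(1+\ell)D_K\le2Rm-1$.*

(d) *If $1/42<\delta\le1/12$, then $2\mu_0+\frac34\ell\le0.98$, $\ 2\mu_0\le0.8$, $\ \rho\le0.561t$ and $\gamma\ge10$.*

(e) *If $\delta\le1/42$, then $\ell\le0.104$, $\ D_L\le1.65\rho$ and $2\mu_0+\ell\le1$. For $\delta\le0.0126$ we have $2\mu_0\le1-15\delta$ and $\gamma\ge7.45$. For $0.0126<\delta\le1/42$ we have $2\mu_0\le0.794$ and $\gamma\ge7.98$.*

**Proof.** (a) For $\ell>0$ the claim is equivalent to $\beta(1/2-w_L)\le g\cdot(Rm-1/2)$ at $y=1-m$. The ratio $\beta/(Rm-1/2)$ is at most $0.761$, $0.75$, $0.54$ and $0.415$ for $t\ge0.05$, $1/18$, $1/9$ and $1/8$, respectively. The remaining inequalities are piecewise linear.

(b) Use $D_K\le0.1384+1.14(\delta-1/12)$ and the third bound in (2).

(c) Use the second bound in (2). The left side is then convex, and the endpoints give $0.1968\le0.1972$ and $0.258\le0.289$.

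(d) Replace $\ell$ by $11\delta-0.053$. At the ends of the three relevant rows of Table 2, the expression $0.98\rho-d-\ell(D_K+\frac34\rho)$ is at least
$$0.0029,\ 0.0006;\qquad 0.0019,\ 0.0013;\qquad 0.0048,\ 0.0068.$$
In each row it is a quadratic within 0.0003 of its chord. The expression $0.8\rho-d-\ell D_K$ is concave in each row and positive at the ends.

The remaining claims, including (e), follow from Table 2 and the first bound in (2). ∎

Let $r_1(\delta)$ be the ratio $d/\rho$ given by the first row of Table 2. Define
$$\bar r(\delta)=\min\{r_1(\delta),\,36.6(0.0397-\delta)\}\qquad\text{for }0\le\delta\le0.0397,$$
with $\bar r=1$ to the left of this interval and $\bar r=0$ to the right. This function is continuous, its slope is at least $-36.6$, and $\bar r\ge r$. Also $\bar r(1/6-x)\le r_x$ for critical $x$.

Let $\Delta$ be an auxiliary random variable with $\Pr(\Delta>\delta)=\bar r(\delta)$. Integration gives $2\,\mathbb E\Delta\le0.0474$.

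### 4.2 Invariants

At a node, we use the following probabilities:

- $\kappa$ for mode $\mathsf K$, $\nu$ for $\mathsf Q$, and $\mu$ for all modes $\mathsf M_\theta$ together;
- $\lambda$ for $\mathsf L$, $\mathsf Q$ and all $\mathsf M_\theta$ together, and $n=\lambda+\kappa=1-\Pr(\mathsf N)$;
- $\mu[C]$ for the modes $\mathsf M_\theta$ whose $\theta$ satisfies a condition $C$, and $\mu^+=\mu[\theta>0]$.

We will arrange that the following hold at each node, at the time that node is processed. In (I5) and (I6), $z$ is any critical size and $x=\bar z$.

$$\lambda\le V(y_1)\tag{I1}$$
$$n\le(1-\ell(s))V(s)+\ell(s)V(y_2)\qquad(y_1\le s\le y_2)\tag{I2}$$
$$n+0.28\nu\le(1-\ell(s))V(s)+\ell(s)V(0.789)\qquad(0.578\le s\le0.6)\tag{I3}$$
$$\lambda+\mu+\tfrac34\kappa\le\mathbb E_\Delta V(2/3+2\Delta)\tag{I4}$$
$$n+\mu[\theta\ge z]\le r_xY(z)+(1-r_x)V(1-2x)\tag{I5}$$
$$c_xn+0.01665\,\nu+\psi_x\,\mu[\theta>x-\varepsilon]\le c_xV(1-2x)+b_xV(0.36)\tag{I6}$$
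$$\nu\le2V(0.262),\qquad n+\mu^+\le V(0.72),\qquad \mu^++\nu/2\le V(0.36)\tag{I7}$$
$$\begin{gathered}\mu\le V(5/12),\qquad \mu[\theta<0.154]\le0.8\,V(5/12),\\ \mu\le V(s)+1-\ell(1-s)\qquad(1-y_2\le s\le0.45).\end{gathered}\tag{I8}$$

Note that (I2) includes $n\le V(y_2)$. By (1), the left side of (I6) is at most each of
$$c_x(n+\mu^+)+b_x(\mu^++\nu/2),\qquad (c_x+b_x/2)\big(n+\mu[\theta>x-\varepsilon]\big)-\tfrac{b_x}2\Pr(\mathsf L).\tag{3}$$

### 4.3 Requests that need no action

**Lemma 4.** *Suppose that the invariants hold at a node. Then its promise holds, unless its request has size in $(1/4,z_0)$, $(1/3,5/12]$ or $(1/2,y_2)$.*

**Proof.** Sizes of at least $y_2$ always have weight at least 1. Sizes in $(0.45,1/2]$ always have weight at least $1/2$.

For $5/12<m\le0.45$, put $e=1/2-\pi$. By (I1) and (I2),
$$\lambda\le1/2+e,\qquad n\le1/2+e+\ell/2.\tag{4}$$
Hence $\mathbb EU\ge1/2-eD_L-(d+\ell D_K)/2\ge\pi$ by Lemma 3(b).

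A quarter $x\ge z_0$ has weight at least $(1-Rx)/2$ in all modes. The promise follows from $n\le1-\pi$ and $\pi\le1/3$.

Now let $x$ be small and $k=\lfloor1/x\rfloor$. Call $Rx-U$ the *tax*. Superadditivity gives $V(x)\le1/k$ and $jV(x)\le1-V(1-jx)$. So for any $n_j\ge0$ with $\sum jn_j\le1$,
$$V(x)\le\frac1k+\sum_jn_j\Big(1-\frac jk\Big)-\sum_jn_jV(1-jx).\tag{5}$$
Here $n_j$ can be read as a number of bins with $j$ items each. For an ordinary request it suffices to find $n_j$ such that the expected tax is at most $\sum n_jV(1-jx)$ and the *cost* $\sum n_j(1-j/k)$ is at most $Rx-1/k$. The condition $\sum jn_j\le1$ is immediate in each case below.

*Critical requests.* Apply (5) with the total share $1-2q$ in place of 1, using $n_2=T_x-q$ and $n_4=b_x$. This gives
$$\pi\le Rx-(T_x-q)V(1-2x)-qY(z)-b_xV(1-4x).$$
The expected tax is at most $\varphi_x$ times the left side of (I5), plus the left side of (I6). Since $1-4x\ge0.36$, the promise follows.

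*Other sizes $x\le1/6$.* Let $T=Rx-U_L(x)$ and $T'=Rx-h(x)$. Put $B=\min\{T'/2,T'-T\}$ and $A=T'-2B$. Table 1 gives $A+B\ge T$ and $\frac34B\ge0.35x$. So the expected tax is at most $A\lambda+B(\lambda+\mu+\frac34\kappa)$.

By (I1) and (I4), we may use $A$ bins with $j=\lfloor0.45/x\rfloor$, and $B$ bins with $j$ distributed as $\lfloor(1/3-2\Delta)/x\rfloor$. The cost condition becomes
$$\frac Ax\Big(k-\Big\lfloor\frac{0.45}x\Big\rfloor\Big)+\frac BxS\le Rk-\frac1x,\qquad S=\sum_{i=1}^k\bar r\Big(\frac{1/3-ix}2\Big).\tag{6}$$

For $k\ge12$ we have $A=0$, and $B/x$ is at most $0.62844$, $0.67344$ or $0.67969$ for $k\le17$, $k\le41$ or $k\ge42$. Since $S\le k+1-0.2859/x$, condition (6) follows from $(k+1)(1+0.7141B/x)\le Rk$. This holds for $k=15,16,17$ and for all $k\ge23$.

For the remaining $k\ge7$, the two sides of (6) have the following values as $x\downarrow1/(k+1)$. The left side is rounded up and the right side down.

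| $k$ | 7 | 8 | 9 | 10 | 11 | 12 | 13 |
|---|---|---|---|---|---|---|---|
| left | 2.824 | 3.356 | 3.909 | 4.307 | 4.602 | 5.524 | 6.021 |
| right | 2.828 | 3.375 | 3.921 | 4.468 | 5.015 | 5.562 | 6.109 |

| $k$ | 14 | 18 | 19 | 20 | 21 | 22 |
|---|---|---|---|---|---|---|
| left | 6.431 | 8.774 | 9.240 | 9.819 | 10.253 | 10.699 |
| right | 6.656 | 8.843 | 9.390 | 9.937 | 10.484 | 11.031 |

As $x$ increases with $k$ fixed, the right side has slope at least $k^2$. Each varying term of $S$ has slope at most $6.1(k+1)$. At any $x$, at most one term varies if $k\le11$, and at most two otherwise. So the left side has slope at most $3.5(k+1)+18$ or $8.3(k+1)$, respectively, and both are at most $k^2$.

The left side also jumps at two points. At $x=0.09$ the jump is below $0.13$. Just after $x=0.1125$ the inequality reads $3.466\le3.486$. This proves (6) for $k\ge7$.

For $0.154<x\le1/6$, the condition is $B(4+\bar r(1/6-x))\le6Rx-1$. It reads $0.4268\le0.4293$ at $x=0.154$, and the right side grows faster.

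*Sizes $1/6<x\le0.225$.* Let $T=Rx-U_L(x)$. The expected tax is at most $0.35x\,n+(T-0.35x)\lambda$, plus $0.019\nu$ if $1/5<x\le0.211$. Use (I1) together with (I2), or with (I3) in the latter range. We may then take $n_1=0.35x\,\ell(1-2x)$ and $n_2=T-n_1$.

The cost is $0.6T+0.2n_1$ for $x\le1/5$ and $T/2+n_1/4$ for $x>1/5$. By (2), it suffices to check the left ends of the four ranges beginning at $1/6$, $35/198$, $1/5$ and $0.211$. In the second range, use $\ell(1-2x)\le0.67$. The checks read
$$0.0577\le0.0578,\qquad 0.0701\le0.0734,\qquad 0.0590\le0.0593,\qquad 0.0758\le0.0763.$$

*Sizes $0.225<x\le1/4$.* Take $n_1=T$. The cost condition $\frac34T\le Rx-\frac14$ holds. ∎

We also impose a *floor* $\Pr(\mathsf N)\ge f\,V(x)$ at every node whose request has small size $x$. The factor $f$ is as follows.

- For $x\le1/7$, it is $0.29/x$.
- For a critical request $z$, it is the number in $[2,3]$ closest to $(1-Y(z))/V(x)$. Take 3 if $V(x)=0$.
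- For $0.154<x\le1/6$, it is 2.
- For $1/6<x\le0.225$, it is $2-\ell(1-2x)$.
- For $x>0.225$, it is 1.

**Lemma 5.** *The invariants at a node imply its floor.*

**Proof.** By (I2) and superadditivity,
$$\Pr(\mathsf N)\ge\Big((1-\ell(s))\Big\lfloor\frac{1-s}x\Big\rfloor+\ell(s)\Big\lfloor\frac{1-y_2}x\Big\rfloor\Big)V(x).$$
Also $\Pr(\mathsf N)\ge1-V(y_2)\ge1-Y(z)$. This settles $x>1/7$.

For $x\le1/7$, let $j=\lfloor(1-y_2)/x\rfloor\ge2$. If $jx\ge0.29$, we are done. Otherwise $p=(j+1)x$ lies in $(1-y_2,0.433)$. Taking $s=1-p$ gives a factor of at least $p(1-\ell(s)/3)/x$. This is at least $0.29/x$, because (2) implies $\ell(1-p)\le3-0.87/p$. ∎

## 5 Marking the runs

We process the nodes from the leaves upwards. When we come to a node $v$, the runs that stop at $v$ get mode $\mathsf N$. The invariants then hold at $v$, because they hold at its children and $V$ and $Y$ are supermartingales.

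If the promise of $v$ fails, we change the modes of some runs through $v$ until it holds with equality. We must show that this is possible, that promises and floors below $v$ survive, and that the invariants still hold at $v$. By Lemma 4 there are four cases, treated in Sections 5.1–5.4.

For a critical request of size $x$, let $\bar U$ be its weight with the value $h(x)$ used in every mode $\mathsf M_\theta$. For other requests let $\bar U=U$. Thus $\bar U\le U$. A processed node is *saturated* if $\mathbb E\bar U\le\pi$, and *overdrawn* if $\mathbb E\bar U<\pi$. Only critical requests can be overdrawn.

Each case names some requests as *blocking*, always including the critical ones. A run is *locked* if it passes through a saturated blocking node below $v$. A run in mode $\mathsf N$ is also locked if it passes through a node whose floor is tight.

We convert runs one stopping node at a time, and only as long as they are unlocked. The one exception is that $\theta$ may be raised on a locked run, unless that run passes through an overdrawn node. Raising $\theta$ does not change $\bar U$ for any small request. These rules preserve all floors and the promises of all blocking nodes. They also ensure that the subtree of an overdrawn node never changes again.

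Let $\tilde U=(\bar U-q)/(1-2q)$ for critical requests, and $\tilde U=U$ otherwise. At a saturated node with size $x\le0.45$,
$$\mathbb E\tilde U\le V(x),\qquad \tilde U\ge0,\qquad \tilde U\ge1.42x\text{ in }\mathsf N,\qquad \tilde U\ge1.05x\text{ in }\mathsf K.\tag{7}$$
We will sum such bounds over the topmost nodes of a given kind below $v$. By the supermartingale property, the sum of their values $V(s)$, weighted by the probabilities of reaching them, is at most the value $V(s)$ at $v$.

**Lemma 6.** *At an overdrawn node with size $x$, we have $\mu[\theta<0.154]\le2.35\,V(x)$.*

**Proof.** The invariants still hold at this node. Write $V=V(x)\le1/6$, $\xi=x-1/7$ and $B=(Rx-h(x))/2$. By (I4),
$$Rx-\mathbb E\bar U\le B(\lambda+\mu+\tfrac34\kappa)\le B\big(1-(2-r_x)V\big).$$
We have $Rx-B\ge0.1395+0.86\xi$ and $B(2-r_x)\ge0.1155-\xi$. Also $\pi\le0.943V+q(1-n)$, since $n\le Y(z)$. So $\mathbb E\bar U<\pi$ implies $V>0.134+0.034n$.

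The probability in question is at most $n$. By (I8) it is also at most $0.4(1-V)$. These two bounds give the claim. ∎

### 5.1 Large items with $y\le y_1$

Let $e=1-\pi$ and $\beta=1-Ry$, so that $V(1-y)\le e$. All requests of size at most $0.45$ are blocking. We convert $\mathsf K$ to $\mathsf L$ first, and then $\mathsf N$ to $\mathsf L$. Other requests either lose no weight or satisfy their promise in every mode.

Call $1-U(y)$ the *loss* of a run. It is $\beta$ in $\mathsf N$. In $\mathsf K$ it is $(1-c)\beta\le0.06$ for some $c\in[0.739,1]$. It is 0 in all other modes.

At a saturated blocking node with size $x$, let $j=\lfloor(1-y)/x\rfloor$, so that $jx\ge(1-y)/2$. By (7), the loss is at most $0.64\,j\tilde U$ in $\mathsf N$ and $0.26\,j\tilde U$ in $\mathsf K$. Moreover $j\,\mathbb E\tilde U\le V(1-y)$. So the runs locked by saturation lose at most $0.64e$ in total.

Since $f\le1.5j$, the runs locked by floors have probability at most $1.5e$. The total loss on locked runs is therefore at most $(0.64+1.5\beta)e\le e$, and the promise can be reached.

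At that point $1-\lambda-c\kappa=e/\beta\ge4.4e$, which gives (I1). Since $(1-c)\kappa\le e/\beta$, it also gives $\lambda+\frac34\kappa\le1-4e$. We have $\mu\le e$ by (I8), so (I4) holds.

If no run in $\mathsf N$ was converted, the other invariants are unaffected. Otherwise all remaining $\mathsf K$-runs are locked and lose at most $0.26e$. Hence $\Pr(\mathsf N)\ge3e$. Using $\nu\le2e$, we get $n+\mu\le\pi$ and $n+0.28\nu\le\pi$. Together with (3), these imply the other invariants.

### 5.2 Large items with $y_1<y<y_2$

We keep the same notation and blocking requests, and convert $\mathsf N$ to $\mathsf K$. Now $\beta<0.15$, and all modes other than $\mathsf N$ give weight $1+g(y)$.

Consider a topmost saturated blocking node with size $x$. If $x\le1-y$, the argument above bounds its expected loss by $0.47V(1-y)$. Otherwise $x$ is medium, and saturation gives $nD_L\ge Rx-1/2$ at that node. By Lemma 3(a), $n\ge\ell(1-x)\ge\ell(y)$ there, so its expected loss is at most 0.

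The runs locked by floors have probability at most $2e$, since $f\le2\lfloor(1-y)/x\rfloor$. Thus the promise can be reached.

At that point $n=\ell(y)-e/(\beta+g(y))\le\ell(y)-6e$. Since $\nu\le2e$, we get $n+0.28\nu\le\ell(y)\pi$. This gives (I2) and (I3), both for $s\ge y$ and for $s<y$.

By (I8), $\mu\le e+1-\ell(y)$, so $n+\mu\le\pi$. This gives (I4)–(I7), using (3) for (I6). The other invariants are unaffected.

### 5.3 Quarters with $x<z_0$

Let $e=1/3-\pi$. We convert $\mathsf L$ to $\mathsf Q$. Only critical requests and sizes in $(1/5,0.211]$ lose weight, and these are blocking.

Every blocking size is at most $1-3x$, and $V(1-3x)\le3e$. A blocking request has $\tilde U\ge0.135$ in $\mathsf L$. So the locked $\mathsf L$-runs have probability at most $23e$.

Put $u=(1-Rx)/2$. Then
$$\mathbb EU=Rx-n(Rx-u)-(u-U_L(x))\Pr(\mathsf L).$$
Here $n\le2/3+e$, $Rx-u\le0.107$ and $u-U_L(x)\le0.019$. So the promise holds whenever $\Pr(\mathsf L)\le46e$, and it can be reached. When it holds with equality, $\Pr(\mathsf L)\ge46e$.

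Only $\nu$ has changed. By (I7), $n+\mu^+\le1-\pi=2/3+e$, so $\nu\le2/3-45e-\mu^+$. This gives (I7).

The right side of (I3) is at least $(2+\ell(s))\pi\ge2.6\pi$, and the left side is at most $0.854-11e$. The right side of (I6) is at least $(2c_x+b_x)\pi$, which suffices by (1) and the second bound in (3).

### 5.4 Medium items with size $m\le5/12$

Let $m^\circ$ be the request, so that $m=\overline{m^\circ}$. Put $e=1/2-\pi$. Then $V(1-2m)\le2e$. We convert runs to $\mathsf M_{\theta(m^\circ)}$ in the following order:

1. runs in $\mathsf M_\theta$ with $\theta<\theta(m^\circ)$, taking larger $\theta$ first;
2. runs in $\mathsf L$ and $\mathsf Q$;
3. runs in $\mathsf K$, but only if $m\le0.387$ and only while $\lambda<V(y_1)$.

Sizes up to $1/6$ are blocking. If $m\le0.387$, so are sizes up to $0.225$. All blocking sizes are at most $1-2m=2t$.

The only other requests that can lose weight have size $x\in(0.225,1/4]$. Their promises follow from their floors and the inequality $\frac34T\le Rx-\frac14$ in Lemma 4.

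The rules preserve (I1) and leave $n$ unchanged, so (4) holds throughout. The promise says that the relieving runs have probability at least
$$\mu^*=\frac{\lambda D_L+\kappa D_K-Rm+\pi}{\rho}\le\mu_0-\gamma e.\tag{8}$$
Since the promise fails initially, $e<\mu_0/\gamma$.

Call an $\mathsf M$-run *wasted* if it does not relieve $m^\circ$ and passes through an overdrawn node. Let $w$ be the probability of such runs. If $\delta>1/42$, then $w=0$. Otherwise, let $j'=2$ for $\delta\le0.0126$ and $j'=1$ for larger $\delta$. Then $j'$ critical items fit in space $2t$. Lemmas 6 and 3 give
$$w\le4.7e/j'\le(\gamma-3)e.\tag{9}$$

**Lemma 7.** *Let $b$ be the probability of the runs that pass through a saturated blocking node, are not in $\mathsf N$, and do not relieve $m^\circ$, once step 1 is complete. If $\delta>1/42$, then $b\rho\le0.71e$. If $\delta\le1/42$, then $b-V(1/6)\le Ce$, where*
$$C=6.3+60\delta\ \text{ for }\delta\le0.0126,\qquad C=7.76+83\delta\ \text{ otherwise}.$$

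**Proof.** We work at a topmost saturated blocking node, with size $x$. Let $b'$ and $w'$ be the conditional versions of $b$ and $w$ there. Write $V=V(x)$, $G=V(2t)$ and $j=\lfloor2t/x\rfloor$, so that $jV\le G$.

If $x>1/6$, every mode gives weight at least $U_Q(x)$. Saturation and the floor yield
$$b'\le\frac{1-fRx}{U_Q(x)}V\le3.15V.$$
For the last step, use (2). The resulting convex inequalities need only be checked at $x=1/6$, $1/5$, $5/24$ and $0.225$.

If $x\le1/6$, then $h(x)\ge0.21U_Q(x)$. The same argument gives
$$(b'-w')+0.21w'\le C_xV,\qquad C_x=\begin{cases}(1-0.29R)/U_Q(x),&x\le1/7,\\ (1-2Rx)/U_Q(x),&x>1/7.\end{cases}\tag{10}$$
Critical requests need a separate check. If $f<3$, then $1-Y(z)\le\Pr(\mathsf N)$. So saturation gives $\mathbb E\bar U\le0.943V+q\Pr(\mathsf N)$, and (10) follows from $\Pr(\mathsf N)\ge2V$. If $f=3$, apply (7). The constant becomes $(1.0285-3Rx)/(U_Q(x)-q)\le C_x$, and $h(x)-q\ge0.21(U_Q(x)-q)$.

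We have $xC_x\le0.629$ for all $x\le1/6$, and $xC_x\le0.587$ for $x>1/18$. For $x>1/7$ we have $C_x\le3.02+41.5(1/6-x)$.

Suppose that $\delta>1/42$. Then $w'=0$ and $jx\ge t$, so in all cases $b'\le0.63\,G/t$. Summing over the nodes and using $\rho\le0.561t$ gives the first claim.

Suppose that $\delta\le1/42$ and $x\le1/6$. Let $O$ be the weighted sum of $V(x')$ over the topmost overdrawn nodes in this subtree, where $x'$ is the size at such a node. Then $w'\le2.35\,O$ and $j'O\le G$. Also $O\le V(1/6)$ and $V\le V(1/6)$. By (10), $b'\le C_xV+1.86\,O$.

If $j\ge2$, use $jx\ge2tj/(j+1)$ to get
$$b'-V(1/6)\le C_xV+0.86\,O\le(0.881/t+1.72/j')\,G/2.$$
If $j=1$, then $x>t\ge1/7$, and
$$b'-V(1/6)\le(C_x-1)V+1.86\,O\le(4.04+83\delta+3.72/j')\,G/2.$$
Both bounds, as well as the bound for $x>1/6$, are at most $CG/2$. Summing over the nodes proves the second claim. ∎

**The promise can be reached.** Suppose that no further conversion is allowed. If $m>0.387$, then (4) and Lemmas 7 and 3(c) give
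$$Rm-\mathbb EU\le nD_K+b\rho\le Rm-\tfrac12+(D_K+0.71)e\le Rm-\pi.$$

Now let $m\le0.387$. Put $s=V(1/6)$ if $\delta\le1/42$, and $s=0$ otherwise. By superadditivity, $\pi+s\le V(y_1)\le1-\pi$. Either $\lambda=V(y_1)$, or all $\mathsf K$-runs are locked. In both cases,
$$Rm-\mathbb EU\le(1-\pi+\ell/2)D_K-(\pi+s)(D_K-D_M)+b\rho.$$
When $s>0$ we have $D_K-D_M=\rho$. So the promise holds if
$$(b-s)\rho\le(\tfrac12-\mu_0)\rho+(1+D_M-2D_K)e.\tag{11}$$

For $\delta>1/42$, the last coefficient exceeds $0.81$, and (11) follows from Lemma 7.

For $\delta\le1/42$, that coefficient exceeds $0.7396$, and $1-D_L\ge0.838$. Since $e<\mu_0/\gamma$, it suffices to show that
$$C\rho\le0.7396+0.838\Big(\frac1{2\mu_0}-1\Big).$$
For $\delta\le0.0126$, the left side is at most $0.722+3\delta$, and Lemma 3(e) shows that the right side is at least $0.7396+12\delta$. For larger $\delta$, the left side is at most $0.956$ and the right side is at least $0.957$.

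**The invariants are preserved.** We stop when the relieving runs have probability exactly $\mu^*$. Put $\hat\mu=\mu^*+w$. By the order of the conversions, for each of (I4)–(I8) one of two things happens. Either the left side did not increase, or the $\mathsf M$-runs that it counts have probability at most $\hat\mu$. Invariants (I2) and (I3) are unharmed.

By (8) and (9), $\hat\mu\le\mu_0-3e$. Lemma 3 then gives $\hat\mu\le\pi$ and $\hat\mu\le1-\ell$. It also gives $\hat\mu\le0.8\pi$ whenever $\theta(m^\circ)<0.154$. This proves (I8), using $V(s)\ge\pi$ for $s\ge m$ and $\ell(1-s)\le\ell$ for $s<m$.

Let $\bar v=V(y_2)$ and $\tau=\bar v-(1-\pi)\le1/2$. By (I2), $n\le\bar v$ and $n\le1-\pi+\ell\tau^+$. Put $k=1$ if $\delta\le1/42$, and $k=3/4$ otherwise. Lemma 3 gives $\ell(k+D_K/\rho)\le1-r$. Substituting into (8) and using (9), we obtain
$$\lambda+k\kappa+\hat\mu\le\frac{1+r}2-2e+\begin{cases}(1-r)\tau,&\tau\ge0,\\ \tau,&\tau<0.\end{cases}$$
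Treating $r\ge0$ and $r<0$ separately, this yields
$$\lambda+k\kappa+\hat\mu\le2r^+\pi+(1-r^+)\bar v.\tag{12}$$
The value $V(2/3+2\Delta)$ is always at least $\bar v$. With probability $\bar r(\delta)\ge r^+$ it is also at least $2\pi$. So (I4) holds.

The remaining invariants can be affected only if $\delta\le1/42$. In that case (4) and Lemma 3(e) give $n+\hat\mu\le2\pi$, which proves (I7).

Fix a critical $z$ with $x=\bar z$. If $2m\le1-2x$, then $Y(z)\ge V(1-2x)\ge2\pi$. Now (I5) is immediate and (I6) follows from (3).

Otherwise $\delta>1/6-x>0.0126$, so $r\le r_x$. The left side of (I5) can increase only if $z\le\theta(m^\circ)$. In that case $Y(z)\ge2\pi$, and (12) gives (I5).

For (I6) we have $V(1-2x)\ge\bar v\ge n+(1-\ell)\tau^+$ and $V(0.36)\ge\pi$. Also $\nu\le2V(0.262)\le4e$, and
$$\hat\mu\le r_x/2-3.28e+1.65\,\ell\tau^+.$$
It remains to compare the constant terms and the coefficients of $e$ and $\tau^+$. We need
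$$r_x\psi_x\le b_x,\qquad 0.0666+b_x\le3.28\psi_x,\qquad 1.65\,\ell\psi_x\le(1-\ell)c_x.$$
All three follow from (1) and $\ell\le0.104$.

This completes the marking. By Lemma 2, Theorem 1 is proved. ∎

## 6 The algorithm

**Theorem 2.** *For every $\zeta>0$ there is a randomized online bin packing algorithm with asymptotic competitive ratio at most $99/64+\zeta$.*

**Proof.** We use parameters $\eta\le1/42$ and $\varepsilon$, and integers $g_0$ and $b_0$. We take $\eta$ to be a multiple of $\varepsilon$, and $b_0/g_0$ and $b_0/(qg_0)$ to be integers.

Items of size at most $\eta^2$ are packed by Next Fit into boxes of size $\eta$. Each box is treated as one item. By Lemma 1, the resulting list has weight at most $(R+O(\eta))\mathrm{OPT}+O(1)$ in every mode. Its length is $n=O((\mathrm{OPT}+1)/\eta^2)$.

**Generating requests.** An item that is not critical generates its ordinary or medium request on arrival.

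Critical items are divided into classes by their rounded size. Each one is sampled independently with probability $2q$. Within a class, sampled items are packed two at a time into new bins.

Whenever a class has completed $b_0$ such bins, we sort them by their larger item and divide them into $g_0$ equal groups. If $z$ is the largest item in a group, its bins become pairs $z$, and we issue $b_0/(qg_0)$ critical requests $z$. These requests pay for exactly those bins. The spaces that they consume go into a reserve, which is used for the unsampled items of the class.

**Following the strategy.** We run the strategy of Theorem 1 on the requests. For each kind of operation, we perform the cumulative amount rounded down, and we fill the reserves in the same way. Within a step we open bins first, then convert pairs, and then split spaces from large to small.

A medium item chooses a resource at random, using the fractions of the strategy and fresh coins. Whenever a resource or reserved space is missing, we open a new bin in its place. This is a valid online packing.

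The number of substitute bins for a resource is at most the maximum, over time, of its consumption minus its production. There are at most $g_0n/b_0$ labels $z$. So rounding down causes $O(g_0n/b_0)$ substitutes, plus a constant depending on the parameters.

By Doob's maximal inequality, the random choices cause $O(\sqrt p)$ substitutes in expectation for a resource with total fractional demand $p$. By Cauchy–Schwarz, their sum is $O(n\sqrt{g_0/b_0})+o(n)$. The same inequality bounds the expected shortage in the reserves by $o(n)$. Thus the expected number of bins is at most
$$\mathbb E\,F(\sigma)+O(n\sqrt{g_0/b_0})+o(n).$$

**Comparing weights.** Rounding changes each weight by at most $2\varepsilon$. In each class, the number of critical requests exceeds the number of items by at most $o(n)$ in expectation.

It remains to consider mode $\mathsf M_\theta$ and the class $x$ with $x-\varepsilon<\theta<x$. Let $n_\theta$ be the number of its items above $\theta$. The coins are independent of the input. Applying the maximal inequality in sorted order shows that $2qn_\theta+O(\sqrt n)$ of these items are sampled, where the error bound holds in expectation uniformly over $\theta$.

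Each of these items spoils at most one pair. Grouping spoils at most one further group in each batch of $b_0$ bins. Hence at most $2n_\theta+O(n/g_0)+o(n)$ requests of this class have $z>\theta$.

Each such request weighs $\varphi_x$ more than $h(x)$. Each of the $n_\theta$ items weighs $\varphi_x+\psi_x\ge2\varphi_x$ more than $h(x)$, up to rounding. So the items pay for these requests, and
$$\mathbb E\,F(\sigma)\le(R+O(\eta))\mathrm{OPT}+O(\varepsilon n+n/g_0)+o(n).$$
Now choose $\eta$ small, then $\varepsilon$ and $1/g_0$ small, and finally $b_0$ large. ∎

## 7 Lower bound

**Theorem 3.** *Every deterministic or randomized classification algorithm has asymptotic competitive ratio at least $280/181$.*

**Proof.** We follow [4]. Fix $t\ge2$, a sufficiently small $\delta>0$, and a large $N$ divisible by $12\cdot7^t$.

For $j=t,t-1,\dots,1$, the input has a batch of $N$ items of size $7^{-j}+\delta$. It then continues along one of three branches:

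1. $N/3$ items of size $1/2+\delta$;
2. $N$ items of size $1/3+\delta$, followed by $N$ items of size $1/2+\delta$;
3. $7N/6$ items of size $5/14-2\delta$, followed by $7N/6$ items of size $1/2+\delta$.

The input may stop after any batch. After batch $j$ we have $\mathrm{OPT}\le7^{1-j}N/6$.

One item from each batch $j\ge2$ forms a bundle of size below $1/42$. In branches 1 and 2, we attach one bundle to each item of size $1/7+\delta$. In branch 3, each item of size $5/14-2\delta$ shares half a bin with one item of size $1/7+\delta$ or with six bundles. The five stopping points in the branches therefore have optimum at most
$$N/3;\qquad N/2,\ N;\qquad 7N/12,\ 7N/6.$$

Fix the random bits. The algorithm would act in the same way if batch 1 had size $1/7+3\delta$. So it never puts two items of batch 1 in a bin with two items of size $5/14-2\delta$.

Give the items of batch $j$ weight $7^{1-j}$, and all later items weight 1. Consider a bin opened in batch $j$, and let $u$ be the weight it has before the branching. Then $u$ is a multiple of $7^{1-j}$, and the load of the bin exceeds $u/7$. The bin can receive:

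- in branch 1, one item, and only if $u<7/2$;
- in branch 2, two items only if $u<7/3$, and one item only if $u<14/3$;
- in branch 3, two items only if $u<2$, and one item only if $u<9/2$.

In branch 3, the case $u=2$ with two items is excluded as follows. Two items of batch 1 were ruled out above, and any other combination has load at least $2/7+8\delta$.

Summed over all three branches, the weight of this bin is therefore at most $7-7^{1-j}$. A bin opened in a branch has weight at most the number of stopping points at which it is present.

Give multiplier 1 to the five stopping points in the branches and to the one after batch 1. Give multiplier $6\cdot7^{1-j}$ to the stopping point after batch $j\ge2$. A bin opened in batch $j$ is then counted with total multiplier $7-7^{1-j}$. So the weighted sum of the algorithm's costs is at least the total weight of all items, and this remains true in expectation.

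As $t\to\infty$, the total weight tends to $35N/6$. The weighted sum of the bounds on the optimum tends to
$$\Big(\frac1{48}+\frac16+\frac{43}{12}\Big)N=\frac{181}{48}N.$$
The ratio of these two quantities is $280/181$. ∎
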